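# Convection between fractal walls: the optimal exponent for heat transport

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Boussinesq convection in a layer of dimension $n=2$ or $3$ with no-slip isothermal walls. If the walls have finite $d$-dimensional upper Minkowski content, then $\mathrm{Nu}\le C\,\mathrm{Ra}^{1-(n-d)/2}$, uniformly in the Prandtl number. This exponent is optimal: we construct a fixed layer in which every weak solution attains it, up to a logarithmic factor, when the Prandtl number is infinite or large enough in terms of $\mathrm{Ra}$. In particular, the classical bound $\mathrm{Nu}\le C\,\mathrm{Ra}^{1/2}$ is false for general rough walls.

## 1. Introduction

This paper concerns the Boussinesq system

$$
\left\{\begin{aligned}
\mathrm{Pr}^{-1}(\partial_tu+u\cdot\nabla u)-\Delta u+\nabla p&=\mathrm{Ra}\,Te_n,\quad \operatorname{div}u=0&&\text{in }\Omega,\\
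\partial_tT+u\cdot\nabla T&=\Delta T&&\text{in }\Omega,\\
u=0,\quad T&=j&&\text{on }K_j,\ j=0,1.
\end{aligned}\right.\tag{1.1}
$$

Here $\Omega$ is a horizontally periodic layer of dimension $n\in\{2,3\}$ between a hot floor $K_1$ and a cold ceiling $K_0$. The Rayleigh number is $\mathrm{Ra}$ and the Prandtl number is $\mathrm{Pr}\in(0,\infty]$. The mean heat flux through the layer is

$$
\mathrm{Nu}=\Big\langle\int_\Omega|\nabla T|^2\Big\rangle,
$$

where the brackets denote a long-time average. It differs from the usual Nusselt number by a factor depending only on $\Omega$. The problem is to determine how fast $\mathrm{Nu}$ can grow with $\mathrm{Ra}$.

For flat walls, the estimate

$$
\mathrm{Nu}\le C\,\mathrm{Ra}^{1/2}\qquad\text{uniformly in }\mathrm{Pr}\tag{1.2}
$$

goes back to Howard [Ho] and Doering and Constantin [DC]. The exponent $1/2$ is that of the "ultimate regime" proposed by Kraichnan and Spiegel [Kr, Sp]. When $\mathrm{Pr}=\infty$, the bound for flat walls improves to $\mathrm{Ra}^{1/3}$ up to logarithms [DOR, OS].

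Rough walls can carry more heat. Exponents close to $1/2$ have been measured over finite ranges of $\mathrm{Ra}$ [RCCH, ZSSVL], and in simulations with fractal walls the exponent increases with the dimension of the wall [TWDW]. Goluskin and Doering [GD] proved (1.2) when the walls are graphs with square-integrable gradients; see [BN] for Navier-slip conditions. Their constant grows with the $L^2$ norm of these gradients, and their theorem covers neither fractal nor overhanging walls. This leaves the question of whether (1.2) holds for every fixed pair of walls and, if it does not, what replaces it. Bounds for rough walls, and the sharpness of upper bounds, are both among the problems raised in the survey [No].

Much less is known about lower bounds. The branching flows of [DT, Ku] transport heat at or near the rate in (1.2), but they are not required to solve the momentum equation. The lower bound in [FP] is for stochastically forced convection.

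We measure roughness by the condition

$$
\big|\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)<r\}\big|\le M r^{n-d},\qquad 0<r\le1.\tag{1.3}
$$

Every layer satisfies it with $d=n$. It also holds whenever $\partial\Omega$ is $d$-Ahlfors regular; see, for instance, [BMP, Section 2.1]. Set

$$
\gamma=1-\frac{n-d}{2}.
$$

Layers and weak solutions are defined in Section 2.

**Theorem 1.1.** *Let $n-1\le d\le n$, and let $\Omega$ be a layer satisfying (1.3). Then every weak solution of (1.1) with $\mathrm{Ra}\ge1$ and $0<\mathrm{Pr}\le\infty$ satisfies*

$$
\mathrm{Nu}\le C\,\mathrm{Ra}^{\gamma},
$$

*where $C$ depends only on $M$ and $\operatorname{dist}(K_0,K_1)$.*

The main result is that solutions of (1.1) attain this exponent.

**Theorem 1.2.** *Let $n-1\le d<n$ and $d>1$. There are a layer $\Omega$ satisfying (1.3) and a constant $c>0$ with the following property. For each $\mathrm{Ra}\ge2$ there is $\mathrm{Pr}_0<\infty$ such that every weak solution of (1.1) with $\mathrm{Pr}_0\le \mathrm{Pr}\le\infty$ satisfies*

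$$
\mathrm{Nu}\ge c\,\frac{\mathrm{Ra}^{\gamma}}{(\log \mathrm{Ra})^{\beta}}.
$$

*Here $\beta=8$ if $n=3$, and $\beta=8/(d-1)$ if $n=2$.*

The layer does not depend on $\mathrm{Ra}$, on $\mathrm{Pr}$ or on the solution. For each $d\in(n-1,n)$ it is a counterexample to (1.2), and at infinite Prandtl number all of its solutions satisfy $\mathrm{Nu}=\mathrm{Ra}^{\gamma+o(1)}$. Thus every exponent in $(1/2,1)$ occurs, while no layer has an exponent above $1$. We know of no earlier example in which solutions of (1.1) exceed the exponent $1/2$.

Two limitations should be noted. The threshold $\mathrm{Pr}_0$ depends on $\mathrm{Ra}$, so we do not decide whether $1/2$ can be exceeded at a fixed finite Prandtl number. Also, the walls in Theorem 1.2 interlock and are not graphs.

The upper bound follows the background method: the boundary temperature is extended into $\Omega$, and the heat flux is estimated through the extension. We choose an extension that produces its own Hardy inequality, so the walls need no regularity.

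For the lower bound, we carve a chamber into each wall and close both of its ends with a filter. A filter consists of two trees of pipes joined by many thin capillaries. Its geometry is related to the flows of [DT, Ku] and to dendritic heat exchangers [Be]. The central estimate is that the velocity is small in *every* capillary, whatever the temperature field. Consequently each chamber takes on nearly the temperature of its wall. The two chambers stand side by side, so buoyancy drives a circulation through them. The capillaries are so numerous that this circulation carries a large flux.

### 1.1. Outline

Section 2 contains definitions and standard tools. Section 3 constructs the extension of the boundary temperature. Section 4 builds the layer of Theorem 1.2, and Section 5 estimates the velocity and temperature in it. Both theorems are proved in Section 6.

## 2. Definitions and preliminaries

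### 2.1. Layers and weak solutions

Let $X=(\mathbb R/10\mathbb Z)^{n-1}\times\mathbb R$. The period, and the height in the next definition, are fixed only for convenience.

**Definition 2.1.** A *layer* is a connected open set $\Omega=X\setminus(K_0\cup K_1)$, where $K_1\supset\{x_n\le-4\}$ and $K_0\supset\{x_n\ge4\}$ are disjoint closed sets.

We write $\|\cdot\|_U$ for the $L^2(U)$ norm, and omit $U$ when $U=\Omega$. Fix a Lipschitz function $\tau_0:X\to[0,1]$ that equals $j$ near $K_j$, and put

$$
\mathcal A=\tau_0+H^1_0(\Omega),\qquad V=\{v\in H^1_0(\Omega;\mathbb R^n):\operatorname{div}v=0\}.
$$

Elements of $\mathcal A$ are extended by $j$ on $K_j$, and elements of $V$ by zero. Integration along vertical lines gives $\|\nabla\tau\|^2\ge10^{n-1}/8\ge1$ for all $\tau\in\mathcal A$.

**Definition 2.2.** A *weak solution* is a pair with

$$
u\in L^2_{loc}([0,\infty);V),\qquad T-\tau_0\in L^2_{loc}([0,\infty);H^1_0(\Omega)),\qquad 0\le T\le1,
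$$

which satisfies the momentum equation tested against $V$ and the heat equation tested against $H_0^1(\Omega)$, as distributions in time. We also require that, for some constant $C_u$ and all $t>0$,

$$
\int_0^t\|\nabla u\|^2\le C_u+\mathrm{Ra}\int_0^t\!\!\int_\Omega Tu_n.\tag{2.1}
$$

For finite $\mathrm{Pr}$, condition (2.1) follows from Leray's energy inequality. For $\mathrm{Pr}=\infty$ it is automatic, because at almost every time

$$
\int_\Omega\nabla u:\nabla v=\mathrm{Ra}\int_\Omega Tv_n\qquad\text{for all }v\in V.\tag{2.2}
$$

Weak solutions exist by the usual Galerkin approximation of the velocity, which needs no boundary regularity.

The heat equation gives $\partial_tT\in L^2_{loc}([0,\infty);H^{-1})$, so the chain rule in time is available. Testing with $T-\tau$, where $\tau\in\mathcal A$ is bounded, we get

$$
\frac12\frac{d}{dt}\|T-\tau\|^2+\|\nabla T\|^2=\int_\Omega\nabla T\cdot\nabla\tau+\int_\Omega\tau\,u\cdot\nabla T.\tag{2.3}
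$$

By (2.1), (2.3) and Poincaré's inequality, the time averages of $\|\nabla u\|^2$ and $\|\nabla T\|^2$ stay bounded as $t\to\infty$.

We define $\langle f\rangle$ as the limit of $t^{-1}\int_0^tf$ along an arbitrary ultrafilter converging to $\infty$. All results hold for every such choice, and hence for both the upper and the lower limit. Note that $\mathrm{Nu}\ge1$.

### 2.2. Balance laws

Let $\eta\in C^2([0,1])$ and $\zeta\in W^{1,\infty}(\Omega)$ be such that $\zeta\eta'(T)\in H^1_0(\Omega)$ at almost every time. Testing the heat equation with this function and averaging gives

$$
\Big\langle\int_\Omega\eta(T)\,u\cdot\nabla\zeta\Big\rangle=\Big\langle\int_\Omega\zeta\,\eta''(T)|\nabla T|^2+\eta'(T)\nabla T\cdot\nabla\zeta\Big\rangle.\tag{2.4}
$$

**Lemma 2.3.** *Every weak solution in a layer satisfies $\langle\|\nabla u\|^2\rangle\le40\,\mathrm{Ra}\,\mathrm{Nu}$.*

*Proof.* Identity (2.4) applies whenever $\eta'(0)=\eta'(1)=0$. With $\zeta=1$, it shows that $\langle\int g(T)|\nabla T|^2\rangle=0$ for every continuous $g$ of mean zero on $[0,1]$. So for every continuous $g$,

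$$
\Big\langle\int_\Omega g(T)|\nabla T|^2\Big\rangle=\mathrm{Nu}\int_0^1g.
$$

Now take $\zeta=x_n$, and choose $\eta$ so that also $0\le\eta'\le1$ and $\int_0^1|\eta''|\le2$. The right side of (2.4) is at most $8\,\mathrm{Nu}+|\Omega|^{1/2}\mathrm{Nu}^{1/2}\le40\,\mathrm{Nu}$. Such functions $\eta$ approximate the identity uniformly. Thus $\langle\int Tu_n\rangle\le40\,\mathrm{Nu}$, and (2.1) finishes the proof. ∎

### 2.3. Divergence-free fields and subsolutions

We use Bogovskiĭ's theorem [Ga, Section III.3]. If $U$ is a bounded connected Lipschitz domain and $f\in L^2(U)$ has mean zero, then $f=\operatorname{div}z$ for some $z\in H^1_0(U)$ with $\|\nabla z\|_U\le C\|f\|_U$. The constant is invariant under dilations. In particular, every $H^{1/2}$ boundary datum with zero total flux has a divergence-free $H^1$ extension.

The symbols $A_0,A_1,\dots$ denote absolute constants, each at least $1$.

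**Lemma 2.4.** *Let $N$ be a cube and $\Sigma$ one of its faces. Suppose that $v\in H^1(N;\mathbb R^n)$ vanishes on the faces adjacent to $\Sigma$ and has zero flux through $\Sigma$. Then there is a divergence-free $\tilde v\in H^1(N;\mathbb R^n)$ that equals $v$ on $\Sigma$, vanishes on the other faces, and satisfies $\|\nabla\tilde v\|_N\le A_0\|\nabla v\|_N$.*

*Proof.* Let $\zeta$ be the affine function equal to $1$ on $\Sigma$ and $0$ on the opposite face. Poincaré's inequality bounds $\|\nabla(\zeta v)\|_N$ by a multiple of $\|\nabla v\|_N$. Since $\operatorname{div}(\zeta v)$ has mean zero, Bogovskiĭ's theorem removes it. ∎

We also use the local boundedness of parabolic subsolutions, which follows from Moser iteration; see [AS] and [NU, Section 3]. Write $B_r=B(0,r)$.

**Lemma 2.5.** *Let $n\le3$. Let $f\ge0$ be a bounded weak subsolution of $\partial_tf+b\cdot\nabla f-\Delta f=0$ in $B_{1/4}\times(-1,0)$, with $\nabla f\in L^2$, $\operatorname{div}b=0$ and $\|b\|_{L^\infty_tL^6_x}\le A$. Then*

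$$
\operatorname*{ess\,sup}_{B_{1/8}\times(-1/2,0)}f\le C(A)\,\|f\|_{L^2(B_{1/4}\times(-1,0))}.
$$

## 3. Extension of the boundary temperature

The next proposition bounds the heat flux by a capacity of the hot wall.

**Proposition 3.1.** *Every weak solution in a layer satisfies*

$$
\mathrm{Nu}\le4\inf_{\tau\in\mathcal A}\int_\Omega\big(|\nabla\tau|^2+320\,\mathrm{Ra}\,\tau^2\big).
$$

*Proof.* Put $\mu=320\,\mathrm{Ra}$, and let $\tau$ be the minimizer. Then $\Delta\tau=\mu\tau$ in $\Omega$, and truncation shows that $0\le\tau\le1$.

We use the standard derivation of a Hardy inequality from a positive supersolution, here $2-\tau$. For $\varphi\in C_c^\infty(\Omega)$, test the equation with $\varphi^2/(2-\tau)$. This gives

$$
\mu\int\frac{\tau\varphi^2}{2-\tau}=-\int\Big(\frac{2\varphi\nabla\varphi\cdot\nabla\tau}{2-\tau}+\frac{\varphi^2|\nabla\tau|^2}{(2-\tau)^2}\Big)\le\int|\nabla\varphi|^2.
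$$

By density, $\|\tau u\|^2\le2\mu^{-1}\|\nabla u\|^2$. Lemma 2.3 then gives $\langle\|\tau u\|^2\rangle\le\mathrm{Nu}/4$. Averaging (2.3) and applying the Cauchy–Schwarz inequality, we obtain

$$
\mathrm{Nu}\le\mathrm{Nu}^{1/2}\|\nabla\tau\|+\tfrac12\mathrm{Nu}.
$$

Hence $\mathrm{Nu}\le4\|\nabla\tau\|^2$. ∎

## 4. Construction of the layer

Fix $d$ as in Theorem 1.2, and set

$$
\lambda=2^{-n/d}\in\big(\tfrac14,\tfrac12\big),\qquad \sigma=\tfrac1{10}\big(\tfrac12-\lambda\big),\qquad w=\sigma/L.
$$

There are three parameters, to be chosen in this order: a large integer $L$, a small number $\theta\in(0,w)$, and a large integer $k_0$. In Sections 4 and 5, constants $C$ may depend on $d$ and $L$. Constants $C_\theta$ may also depend on $\theta$.

### 4.1. Filters

Consider an axis-parallel cube of side $\ell$. Its two *ports* are the $(n-1)$-dimensional cubes of side $w\ell$ at the centers of the faces perpendicular to $e_1$. We call them the left and right ports.

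The *neck* of a port $\Sigma$ is $\Sigma+(-\sigma\ell,\sigma\ell)e_1$. The port divides it into an inner and an outer *half-neck*. Each half-neck is a row of $L$ cubes of side $w\ell$, called *cells*.

The *children* of $Q=(-\frac12,\frac12)^n$ are the $2^n$ cubes of side $\lambda$ centered at $(\pm\frac14,\dots,\pm\frac14)$. Choose two connected Lipschitz domains in $Q$, outside the children and with disjoint closures. We call them the left and right *headers*, and require the following.

- The left header contains the left inner half-neck of $Q$ and the left outer half-necks of all the children. The lateral faces of these half-necks lie in its boundary.
- Its closure meets $\partial Q$ and the closed children only in their closed left ports.
- The right header has the same properties, with "right" in place of "left".

Headers are obtained by thickening two disjoint polygonal trees that join the free ends of the half-necks. Such trees clearly exist if $n=3$. If $n=2$, the left tree follows the left and top margins of $Q$ and then descends the right side of the central vertical gap, stopping at the lower port. The right tree is its reflection in the origin.

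The *capillary* of $Q$ consists of the two inner half-necks of $Q$, joined by the thin tube $\{x\in Q:|x_i|<\theta/2\text{ for }i\ge2\}$. Children, headers and capillaries of other cubes are defined by translation and dilation.

**Definition 4.1.** Start with a cube of side $s$. Its descendants of level $j$ are $2^{nj}$ cubes of side $\ell_j=s\lambda^j$. The *filter* of depth $m\ge1$ is the union of the headers of all cubes of levels $0,\dots,m-1$, the capillaries of all cubes of level $m$, and all the ports.

We refer to headers and capillaries as *pieces*. The left headers of a filter form one tree and the right headers form another. Inside the filter, these trees communicate only through the capillaries.

### 4.2. The layer

Let $a=2$ if $n=3$, and $a=2/(d-1)$ if $n=2$. For $k\ge k_0$ put

$$
s_k=k^{-a},\qquad H_k=1+3\sum_{j\ge k}s_j.
$$

We take $k_0\ge2$ large enough that $H_{k_0}\le2$.

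Let $\Gamma_k$ be the rectangular curve in the $(x_1,x_n)$ coordinate plane with vertices $(\pm(1+H_k),\pm H_k)$. The *pipe* around it is the set of points at $\ell^\infty$ distance less than $ws_k/2$ from it.

Consider the four cubes of side $s_k$ centered at the points of $\Gamma_k$ with $x_1=\pm\frac32$. In each of them, replace the pipe by a filter of depth $k$. Call the resulting open set the *channel* $\mathcal C_k$. Distinct channels have disjoint closures, since $\Gamma_k$ is at distance at least $3s_k$ from all later rectangles.

Define

$$
\begin{aligned}
K_1&=\big(\{x_n\le-4\}\cup\{-4\le x_1\le-1,\ x_n\le3\}\big)\setminus\textstyle\bigcup_k\mathcal C_k,\\
K_0&=\big(\{x_n\ge4\}\cup\{1\le x_1\le4,\ x_n\ge-3\}\big)\setminus\textstyle\bigcup_k\mathcal C_k.
\end{aligned}
$$

A hot rib rises from the floor, and a cold rib hangs beside it from the ceiling. Each channel has one vertical side and two filters in each rib. The set $\Omega=X\setminus(K_0\cup K_1)$ is a layer.

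**Lemma 4.2.** *This layer satisfies (1.3).*

*Proof.* We use the inequality $\min(r,\ell)\le r^{n-d}\ell^{1-n+d}$. In a piece of level $j$, the points within distance $r$ of $\partial\Omega$ have measure at most

$$
C_\theta\,\ell_j^{n-1}\min(r,\ell_j)\le C_\theta\,\ell_j^d\,r^{n-d}.
$$

Since $2^{nj}\ell_j^d=s_k^d$, the filters of $\mathcal C_k$ contribute at most $C_\theta\,k\,s_k^dr^{n-d}$. Its pipe contributes at most $Cs_k^{n-2}\min(r,s_k)\le Cs_k^{d-1}r^{n-d}$. Both bounds are summable in $k$. The fluid outside the ribs contributes at most $Cr$. ∎

### 4.3. Fields with unit flux

Fix a smooth $\phi\ge0$ with integral $1$ and compact support in $(-\frac12,\frac12)^{n-1}$. The *standard flow* in a straight pipe of width $\varrho$ along the $x_1$-axis is

$$
\varrho^{1-n}\phi(x'/\varrho)\,e_1,\qquad x'=(x_2,\dots,x_n).
$$

It is divergence-free and has unit flux. We use its translates and rotations in other straight pipes.

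On the capillary of $Q$, consider divergence-free $H^1$ fields that equal the standard flow on both ports and vanish on the rest of the boundary. Let $\Phi$ be the one of least Dirichlet energy, and let $R$ be that energy. Each cross-section of the thin tube carries unit flux, so Poincaré's inequality on cross-sections gives

$$
R\ge\tfrac12\theta^{-n-1}\ge1.\tag{4.1}
$$

For each header of $Q$ and each child, fix a divergence-free $H^1$ field on the header with the following boundary values. It equals the standard flow on the port of $Q$ and on the port of that child, and it vanishes on the rest of the boundary. These fields do not depend on $\theta$.

We transfer all these fields to cubes of side $\ell$ by the scaling $\ell^{1-n}\Phi(x/\ell)$, which preserves flux.

Let $P$ be a capillary in a filter of side $s$ and depth $m$, and write $\delta=\ell_m$. Joining the fields above along the ancestors of $P$ gives a divergence-free field $\Phi^P$. It carries unit flux from the left port of the filter, through $P$, to the right port. It is supported in $P$ and in two headers of each level $j<m$. On such a header $U$,

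$$
\|\nabla\Phi^P\|_U\le C\ell_j^{-n/2},\qquad\|\Phi^P\|_{L^1(U)}\le C\ell_j.\tag{4.2}
$$

On the capillary,

$$
\|\nabla\Phi^P\|_P^2=R\delta^{-n},\qquad\|\Phi^P\|_{L^1(P)}\le C\sqrt R\,\delta.\tag{4.3}
$$

Finally, the pipe of width $ws$ around any rectangle used below carries a divergence-free *pipe field* of unit flux. This is the standard flow, except within distance $s$ of the corners, where we use a rescaled fixed field. Its energy is at most $Cs^{-n-1}\le Cs^{-4}$. Its $L^1$ norm is at most $C$, and the corners contribute at most $Cs$ to that norm.

## 5. Estimates in a channel

In this section $\mathrm{Pr}=\infty$. Fix a channel. Write $s$ and $m$ for the side and depth of its filters, and set

$$
\delta=s\lambda^m,\qquad G=s^{-2}\,\mathrm{Ra}.
$$

### 5.1. The velocity

**Proposition 5.1.** *If $L$ is large enough, and $\theta$ is small enough in terms of $d$ and $L$, then the following holds. Whenever $u\in V$ satisfies (2.2) with $|T|\le1$, every capillary $P$ of the channel satisfies*

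$$
\delta^{-n/2}\|\nabla u\|_P\le C_\theta G.
$$

We treat the two filters in the hot rib. The argument in the cold rib is the same.

Let $q_P$ be the flux of $u$ through a capillary $P$ in the direction $e_1$. With maxima taken over both filters, define

$$
Y=\delta^{-n}\max_P|q_P|,\qquad E=\delta^{-n/2}\max_P\|\nabla(u-q_P\Phi^P)\|_P,
$$

$$
g_j=\ell_j^{-n/2}\max\{\|\nabla u\|_U:U\text{ is a piece of level }j\},\qquad 0\le j\le m.
$$

Also put $\ell_{-1}=s/\lambda$ and $g_{-1}=\ell_{-1}^{-n/2}\|\nabla u\|$. Taking $v=u$ in (2.2) shows that

$$
\|\nabla u\|\le C\,\mathrm{Ra},\qquad g_{-1}\le CG.\tag{5.1}
$$

We will repeatedly use the following consequence of Poincaré's inequality. If $v\in V$ is supported in a ball of radius $2\ell$, then $\|v\|_{L^1}$ is at most an absolute constant times $\ell^{1+n/2}\|\nabla v\|$.

The first lemma says that long necks nearly decouple adjacent pieces. It is an estimate of Saint-Venant type, in the spirit of [LS].

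**Lemma 5.2.** *For $0\le j<m$,*

$$
g_j\le A_1L^{-1/2}(g_{j-1}+g_{j+1})+C(2\lambda)^{n(m-j)}Y+C\lambda^jG.
$$

*Proof.* Let $U$ be a header of level $j$. At each of its $2^n+1$ ports there is a half-neck lying outside $U$. In each of these half-necks, choose a cell on which $\int|\nabla u|^2$ is smallest. Let $Z$ be the union of the chosen cells, and let $U'$ be $U$ prolonged along the necks up to those cells. Since $\lambda^{-n}\le64$ and $2\lambda<1$,

$$
\|\nabla u\|_Z^2\le\frac{\ell_{j-1}^ng_{j-1}^2+2^n\ell_{j+1}^ng_{j+1}^2}{L}\le\frac{64\,\ell_j^n}{L}(g_{j-1}+g_{j+1})^2.\tag{5.2}
$$

Let $F$ be the linear combination of the fixed header fields on $U$ that has the same flux as $u$ through the port of each child. By the divergence theorem, the fluxes also agree at the remaining port. Continue $F$ along the necks by multiples of the standard flow.

The flux of $u$ through a child is the sum of $2^{n(m-j-1)}$ of the numbers $q_P$. Therefore

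$$
\|\nabla F\|_{U'\cup Z}\le C\ell_j^{-n/2}\,2^{n(m-j)}\delta^nY=C\ell_j^{n/2}(2\lambda)^{n(m-j)}Y.\tag{5.3}
$$

The field $u-F$ has zero flux through each neck. By Lemma 2.4, there is $v\in V$, supported in $\overline{U'\cup Z}$, with

$$
v=u-F\ \text{ on }U',\qquad\|\nabla v\|_Z\le A_0\|\nabla(u-F)\|_Z.
$$

Write

$$
x=\|\nabla u\|_{U'},\qquad y=\|\nabla u\|_Z,\qquad z=\|\nabla F\|_{U'\cup Z}+\mathrm{Ra}\,\ell_j^{1+n/2}.
$$

Using $v$ in (2.2) gives, with an absolute constant $A$,

$$
x^2\le xz+A_0\,y(y+z)+A\,z(x+y+z).
$$

Hence $x$ is at most an absolute constant times $y+z$. Now apply (5.2) and (5.3). ∎

**Lemma 5.3.** *We have $E\le A_2\,g_{m-1}+C(Y+G)$.*

*Proof.* Let $P$ be a capillary. At each of its two ports, take the adjacent cell of the outer half-neck. This cell lies in a header of level $m-1$.

On that cell, subtract $q_P$ times the standard flow from $u$. The difference has zero flux, and its trace on the port is that of $u-q_P\Phi^P$. Reflect each component evenly across the port, and apply Lemma 2.4 in the adjacent inner cell.

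Adding the results for the two ports gives a divergence-free field $\tilde v$ on $P$, with the same boundary values as $u-q_P\Phi^P$. It satisfies

$$
\|\nabla\tilde v\|_P\le 2A_0\big(\ell_{m-1}^{n/2}g_{m-1}+C\delta^{n/2}Y\big).
$$

The field $v=u-q_P\Phi^P-\tilde v$ is divergence-free and belongs to $H^1_0(P)$. By minimality of $\Phi$, we have $\int_P\nabla\Phi^P:\nabla v=0$. Thus (2.2) yields

$$
\|\nabla v\|_P\le\|\nabla\tilde v\|_P+C\,\mathrm{Ra}\,\delta^{1+n/2}.
$$

The lemma follows because $\ell_{m-1}^{n/2}\le8\delta^{n/2}$. ∎

*Proof of Proposition 5.1.* Put $\kappa=A_1L^{-1/2}$, and fix $L$ so that

$$
32A_2\kappa\le1.
$$

Let $S=g_0+\dots+g_{m-1}$. Sum the inequalities of Lemma 5.2. Since $2\lambda<1$ and $\kappa\le1/4$, and by (5.1),

$$
S\le2\kappa g_m+C(Y+G).
$$

By (4.3) and Lemma 5.3,

$$
g_m\le\sqrt R\,Y+E\le\sqrt R\,Y+A_2S+C(Y+G).
$$

Combining these estimates gives

$$
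S\le4\kappa\sqrt R\,Y+C(Y+G),\qquad E\le\tfrac18\sqrt R\,Y+C(Y+G).\tag{5.4}
$$

It remains to bound $Y$. Take a capillary $P$ in the lower hot filter and a capillary $P'$ in the upper one. Define $v\in V$ to be $-\Phi^P$ in the lower filter and $\Phi^{P'}$ in the upper filter. Complete it with the pipe field around the boundary of the rectangle

$$
-1-H_k\le x_1\le0,\qquad |x_n|\le H_k,
$$

where $k$ is the index of the channel. The side $x_1=0$ lies in the fluid between the ribs, so this loop avoids the cold filters.

Use $v$ in (2.2). The terms are as follows.

- By (4.3), the two capillaries contribute $R\delta^{-n}(q_{P'}-q_P)$ to the left side, with an error of at most $2\sqrt R\,E$.
- By (4.2), the headers contribute at most $CS$ in absolute value.
- By (5.1), the pipe contributes at most $Cs^{-2}\|\nabla u\|\le CG$ in absolute value.
- The right side is bounded by $\mathrm{Ra}\,\|v\|_{L^1}\le C\sqrt R\,G$.

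Together with (5.4), this shows that for all such $P$ and $P'$,

$$
R\delta^{-n}|q_P-q_{P'}|\le\tfrac14RY+C\sqrt R\,(Y+G).
$$

By the triangle inequality, twice this bound holds for any two capillaries in the two filters.

The fluxes $q_P$, summed over both filters, add up to zero. This is the divergence theorem in the pipe that joins their left ports. Therefore $\max_P|q_P|$ is at most the largest difference of two fluxes, and

$$
RY\le\tfrac12RY+C\sqrt R\,(Y+G).
$$

The constant $C$ does not depend on $\theta$. By (4.1), we may take $\theta$ so small that $\sqrt R\ge4C$. Then $Y\le G$, and (5.4) gives $g_m\le\sqrt R\,Y+E\le C_\theta G$. ∎

### 5.2. The temperature

Remove from the channel the middle cross-section of each capillary. Let $W_1$ be the resulting component that contains the left vertical side, and let $W_0$ be the one that contains the right vertical side. These are the two chambers. The boundary of $W_j$ consists of middle cross-sections and points of $K_j$.

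**Proposition 5.4.** *If $\theta$ is small enough, there is $c_*=c_*(d,L,\theta)>0$ such that the following holds. If $\mathrm{Ra}\le c_*\lambda^{-2m}$, then every weak solution satisfies*

$$
\Big\langle\int_{W_1}\big(\tfrac78-T\big)_+^4\Big\rangle=\Big\langle\int_{W_0}\big(T-\tfrac18\big)_+^4\Big\rangle=0.
$$

*Proof.* Let $y$ be the center of a hot capillary. For $x\in B_{1/4}$, define

$$
f(x,t)=1-T(y+\delta x,\delta^2t),\qquad b(x,t)=\delta\,u(y+\delta x,\delta^2t).
$$

In this ball the fluid occupies only the thin tube, whose measure is at most $\theta^{n-1}$. Both $f$ and $b$ vanish outside the tube. By Proposition 5.1, at almost every time,

$$
\|\nabla b\|_{B_{1/4}}\le C_\theta\,\delta^2G=C_\theta\lambda^{2m}\,\mathrm{Ra}\le1,
$$

provided that $c_*$ is small. Since $b$ vanishes on at least half of the ball, the Sobolev–Poincaré inequality bounds $\|b\|_{L_t^\infty L^6_x}$ by an absolute constant.

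The function $f$ is nonnegative, solves $\partial_tf+b\cdot\nabla f=\Delta f$ in the tube, and vanishes on the tube's wall. It is therefore a subsolution in the whole ball. To see this, test with $\varphi\min(f/\varepsilon,1)$, where $\varphi\ge0$, and let $\varepsilon\to0$.

Since $f\le1$, Lemma 2.5 gives

$$
f\le A_3\,\theta^{(n-1)/2}\qquad\text{in }B_{1/8}\times(1,\infty).
$$

Choose $\theta$ so that the right side is at most $1/8$. Then, for $t>\delta^2$, we have $T\ge7/8$ in all the balls $B(y,\delta/8)$.

Take $\zeta\in W^{1,\infty}(\Omega)$ equal to the indicator function of $W_1$ outside these balls, and let $\eta(T)=(\frac78-T)_+^4$. The function $\zeta\eta'(T)$ belongs to $H_0^1(\Omega)$, because $\zeta$ vanishes near $K_0$ and $\eta'(1)=0$.

For $t>\delta^2$, all terms in (2.4) that contain $\nabla\zeta$ vanish. What remains is

$$
\Big\langle\int_{W_1}\big|\nabla\big(\tfrac78-T\big)_+^2\big|^2\Big\rangle=0.
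$$

At these times $(\frac78-T)_+^2\in H^1_0(W_1)$, so Poincaré's inequality proves the assertion for $W_1$. For $W_0$, repeat the argument with $T$ in place of $1-T$. ∎

### 5.3. The heat flux

The parameters $L$ and $\theta$ are now fixed.

**Proposition 5.5.** *If $k_0$ is large enough and $\mathrm{Ra}\le c_*\lambda^{-2m}$, then every weak solution satisfies*

$$
\mathrm{Nu}\ge c\,s^4\lambda^{(n-d)m}\,\mathrm{Ra},
$$

*where $c>0$ does not depend on the channel or on $\mathrm{Ra}$.*

*Proof.* Define a field $\Psi\in V$ that carries unit flux around the whole channel, upward on the hot side and downward on the cold side. In the pipe, it is the pipe field. In each of the four filters, it is $\pm2^{-nm}\sum_P\Phi^P$.

A piece of level $j$ then carries flux $2^{-nj}$. Since $(2\lambda)^n=\lambda^{n-d}<1$, estimates (4.2) and (4.3) give

$$
\|\nabla\Psi\|^2\le Cs^{-4}+C_\theta\sum_{j=0}^m2^{-nj}\ell_j^{-n}\le C_\theta\,s^{-4}\lambda^{-(n-d)m}.\tag{5.5}
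$$

They also show that the $L^1$ norm of $\Psi$ over the filters and corners is at most $C_\theta s$.

On the straight horizontal parts of the pipe, $\Psi_n=0$. The two straight vertical parts have the same length, which is at least $3/2$. One lies in $W_1$ and has $\Psi_n\ge0$. The other lies in $W_0$ and has $\Psi_n\le0$. By Proposition 5.4,

$$
\Big\langle\int_\Omega T\Psi_n\Big\rangle\ge\frac32\Big(\frac78-\frac18\Big)-C_\theta s\ge1
$$

once $k_0$ is large. Now use $\Psi$ in (2.2), average in time, and apply Lemma 2.3:

$$
\mathrm{Ra}\le\Big\langle\int_\Omega\nabla u:\nabla\Psi\Big\rangle\le\|\nabla\Psi\|\,(40\,\mathrm{Ra}\,\mathrm{Nu})^{1/2}.
$$

The proposition follows from (5.5). ∎

## 6. Proofs of the main theorems

*Proof of Theorem 1.1.* Let $r_0=\min\{1,\frac12\operatorname{dist}(K_0,K_1)\}$ and $r=r_0\mathrm{Ra}^{-1/2}$. The function

$$
\tau(x)=\min\big\{1,\big(2-2r^{-1}\operatorname{dist}(x,K_1)\big)_+\big\}
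$$

belongs to $\mathcal A$. By Proposition 3.1 and (1.3),

$$
\mathrm{Nu}\le4\big(4r^{-2}+320\,\mathrm{Ra}\big)Mr^{n-d}\le C\,\mathrm{Ra}^{\gamma}.\qquad∎
$$

A compactness argument carries lower bounds from infinite to large finite Prandtl numbers.

**Lemma 6.1.** *Fix a layer and a value of $\mathrm{Ra}$. Suppose that every weak solution with $\mathrm{Pr}=\infty$ has $\mathrm{Nu}\ge B>0$. Then there is $\mathrm{Pr}_0<\infty$ such that every weak solution with $\mathrm{Pr}\ge\mathrm{Pr}_0$ has $\mathrm{Nu}\ge B/2$.*

*Proof.* Suppose instead that there are solutions $(u_j,T_j)$ with $\mathrm{Pr}_j\to\infty$ and $\mathrm{Nu}<B/2$. Set

$$
D_j=\|\nabla T_j\|^2+(80\,\mathrm{Ra})^{-1}\|\nabla u_j\|^2.
$$

Lemma 2.3 gives $\langle D_j\rangle<3B/4$. Hence there is an integer $t_j\ge0$ with

$$
\int_{t_j}^{t_j+N}D_j\le\tfrac34BN\qquad\text{for }N=1,\dots,j.
$$

Indeed, otherwise $[0,\infty)$ could be divided into intervals of length at most $j$, on each of which the mean of $D_j$ exceeds $3B/4$.

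Translate time by $t_j$. On bounded time intervals, $u_j$ and $T_j-\tau_0$ are then bounded in $L^2H^1_0$, and $\partial_tT_j$ is bounded in $L^2H^{-1}$. Pass to a weakly convergent subsequence. By the Aubin–Lions lemma, $T_j$ converges strongly in $L^2L^2$, so the heat equation passes to the limit.

The inertial terms tend to zero as distributions, because $u_j$ is bounded in $L^2L^4$ and $\mathrm{Pr}_j\to\infty$. The limit is therefore a weak solution with $\mathrm{Pr}=\infty$. By lower semicontinuity, it satisfies $\int_0^N\|\nabla T\|^2\le\frac34BN$ for every $N$. This contradicts the hypothesis. ∎

*Proof of Theorem 1.2.* Let $\Omega$ be the layer of Section 4, with the parameters chosen in Section 5. It satisfies (1.3) by Lemma 4.2.

Given $\mathrm{Ra}\ge2$, let $k\ge k_0$ be the least integer with $\mathrm{Ra}\le c_*\lambda^{-2k}$. Then $\lambda^k\ge c\,\mathrm{Ra}^{-1/2}$ and $k\le C\log\mathrm{Ra}$. Apply Proposition 5.5 to the channel $\mathcal C_k$. For $\mathrm{Pr}=\infty$, it gives

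$$
\mathrm{Nu}\ge c\,k^{-4a}\lambda^{(n-d)k}\,\mathrm{Ra}\ge c\,\frac{\mathrm{Ra}^{\gamma}}{(\log\mathrm{Ra})^{4a}}.
$$

Since $4a=\beta$, Lemma 6.1 completes the proof. ∎

**Remark 6.2.** If $n-1<d<n$, Theorem 1.1 cannot be improved by any prescribed factor $\omega(\mathrm{Ra})$ tending to zero. In this case the sum over levels in Lemma 4.2 is geometric:

$$
\sum_j2^{nj}\ell_j^{n-1}\min(r,\ell_j)\le Cs_k^d\,r^{n-d}.
$$

So (1.3) still holds if the filters of $\mathcal C_k$ are given an arbitrary depth $m_k$. At $\mathrm{Ra}_k=c_*\lambda^{-2m_k}$, Proposition 5.5 gives $\mathrm{Nu}\ge c\,s_k^4\,\mathrm{Ra}_k^{\gamma}$. It suffices to choose $m_k$ so large that $\omega(\mathrm{Ra}_k)/s_k^4\to0$.

**Remark 6.3.** Hausdorff dimension cannot replace condition (1.3) in Theorem 1.1. The boundary constructed above is contained in countably many Lipschitz hypersurfaces together with the limit of the curves $\Gamma_k$. Its Hausdorff dimension is therefore $n-1$ for every $d$.
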